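\documentclass[prb,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{Energy transport in the XYZ spin chain at arbitrarily weak disorder:
Rare barriers, subdiffusion, and the failure of Fourier's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove bounds on energy transport in the interacting random-field XYZ chain at
every disorder strength $W>0$, however small. They hold in an open,
$W$-dependent set of couplings around the transverse-field Ising point. For
uniformly distributed fields we obtain three results. First, the steady-state
current between arbitrary Lindblad baths is almost surely at most
$L^{-\gamma_0}$ for large lengths $L$, with $\gamma_0>1/2$. Second, the
disorder-averaged thermal resistance grows exponentially with $L$. Third, the
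typical conductance is subdiffusive once self-consistent probes are attached to a
vanishing fraction of the sites. For bounded fields whose density has an
inverse-square-root peak at zero, the current is subdiffusive without probes.
Earlier proofs of anomalous transport needed strong or unbounded fields,
arbitrarily weak bonds, or long non-interacting stretches. Ours rests on a
localization theorem for rare regions that loses only a constant factor per bond
and assumes nothing about level statistics.
\end{abstract}

\maketitle

\paragraph{Introduction.}
In one dimension any amount of disorder localizes non-interacting particles.
Interactions are expected to preserve localization at strong disorder \cite{BAA},
which is known as many-body localization (MBL), and to restore ordinary
conduction at weak disorder. Between these regimes, rare insulating regions can
make transport subdiffusive \cite{Agarwal,ZSV}.

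Schulz, Taylor, Hooley, and Scardicchio \cite{Schulz} charted this sequence
numerically for the random-field XYZ chain at Ising anisotropy $\Delta=1.2$.
Fitting the energy current of up to 400 spins to $j^E\sim L^{-\gamma}$, they found
diffusion ($\gamma=1$) below a disorder strength $W_{c1}$ and subdiffusion
($\gamma>1$) above it. The diffusive window widened with the XY anisotropy $\eta$.

Rigorous work has concentrated on strong disorder. Building on the scheme of
Imbrie \cite{Imbrie}, De Roeck, Giacomin, Huveneers, and Pro\'sniak \cite{DGHP}
proved $\gamma>1$ when the random fields greatly exceed all spin-flip couplings;
their construction was examined numerically in \cite{SS}. In the same regime MBL
follows from an assumption on level spacings \cite{Imbrie,DHH,Borgnia}. Other
theorems on slow dynamics use bonds that can be arbitrarily weak
\cite{Baldwin1,Borgnia}, heavy-tailed fields \cite{Baldwin2}, or interactions
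present only on a random subset of sites \cite{DHO}. To our knowledge, no theorem
has excluded even ballistic energy transport for weak bounded fields and uniform
interactions.

Here we treat that regime. The fields may be arbitrarily small compared with the
dominant exchange, and every bond carries the same three couplings.

\paragraph{Summary of main results.}
Let $\lambda=|1-|\eta||+|\Delta|$ be the distance from the transverse-field Ising
points. For every $W>0$ there is a $\lambda_0(W)>0$, independent of $L$, such that
the following hold for $\lambda\le\lambda_0$ and fields uniform on $[-W,W]$.

First, the current obeys $|j^E|\le L^{-\gamma_0}$ with $\gamma_0>1/2$, for any
boundary driving and any bias.

Second, the mean linear-response resistance is at least of order $2^L$ along an
arithmetic progression of lengths. Fourier's law would give order $L$.

Third, the typical conductance is at most $L^{-2\gamma_0}$, and hence
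subdiffusive, in the presence of very dilute self-consistent probes.

Fourth, if the uniform density is replaced by one proportional to $|h|^{-1/2}$ on
$[-W,W]$, the first statement holds with $\gamma_0>1$.

Theorem~\ref{thm:main} states these precisely. We do not prove that the typical
current is subdiffusive for uniform fields without probes, and our region of
couplings does not reach $\Delta=1.2$.

\paragraph{Model.}
In terms of Pauli matrices $X_n,Y_n,Z_n$, the Hamiltonian of \cite{Schulz} reads
\begin{equation}
H=\frac14\sum_{n=1}^{L-1}\big[(1+\eta)X_nX_{n+1}+(1-\eta)Y_nY_{n+1}
+\Delta Z_nZ_{n+1}\big]+\frac12\sum_{n=1}^Lh_nZ_n .
\end{equation}
The fields are independent and symmetrically distributed, with
$\mathbb P(|h_n|\le t)=(t/W)^a$ for $0\le t\le W$ and a fixed $a\in(0,1]$. The
uniform law is $a=1$.

We consider two ways of driving the chain. In the first,
$\dot\rho=-i[H,\rho]+\mathcal L_{\rm left}(\rho)+\mathcal L_{\rm right}(\rho)$,
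where the two Lindblad generators are arbitrary and act on the first two and the
last two spins. This includes the protocol of \cite{Schulz}. The current in a
steady state is $j^E=-\Tr[H\mathcal L_{\rm right}(\rho)]$.

The second defines the linear conductance at infinite temperature. Let
$\mathsf E_n$ be the normalized partial trace over spin $n$, and let
$Q_n=1-\mathsf E_n$. A thermostat of strength $\kappa>0$ at site $n$ adds to
$\dot\rho$ the heat-bath generator
\[
\kappa\big[K_n\mathsf E_n(\rho)K_n^\dagger-\rho\big],\qquad
K_n=e^{-\beta_nQ_nH/2}\big(\mathsf E_ne^{-\beta_nQ_nH}\big)^{-1/2}.
\]
We attach thermostats to sites $1$ and $L$. We may also attach them to interior
sites, with $\beta_n$ tuned so that they inject no net energy. These are
self-consistent probes \cite{probes}; randomly placed dephasing was studied for
free fermions in \cite{TS}.

Write $\rho\propto1-f$ and $\langle A,A'\rangle=2^{-L}\Tr A^\dagger A'$. To first
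order in the $\beta_n$, the steady state and the injected powers $P_n$ satisfy
\begin{equation}
i[H,f]+\kappa\sum_n\xi_n=0,\qquad \xi_n=Q_n(f-\beta_nH),\qquad
P_n=\kappa\langle H,\xi_n\rangle, \label{eq:lr}
\end{equation}
where $n$ runs over the thermostats and $P_n=0$ at each probe. By linearity we set
$\beta_1=0$ and $\beta_L=1$. The conductance is then $G=P_1=-P_L$. The homogeneous
problem and its adjoint both force all $\xi_n=0$, so a solution exists and $G$ is
unique.

\begin{theorem}\label{thm:main}
For every $W>0$ and $a\in(0,1]$ there are $\lambda_0>0$, $c_0>0$, and
$\gamma_0>1/(2a)$ such that the following hold whenever $\lambda\le\lambda_0$.

(i) Almost surely, for all large $L$, every steady state of every boundary driving
has $|j^E|\le L^{-\gamma_0}$.

(ii) Without probes, $\mathbb E[1/G]\ge c\,2^L$ for $L=11,19,27,\dots$, where
$c>0$ depends only on $W$ and $\kappa$.

(iii) Let each interior site carry a probe independently with probability $p$,
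where $L^{-c_0}\le p\le1/2$. For any fixed $\kappa$ and large $L$, we have
$G\le L^{-2\gamma_0}$ with probability at least $1-\exp(-L^{c_0})$.

For $W\le1$ one can take $\lambda_0=\exp[-(2/W)^A]$, with $A$ depending only on
$a$.
\end{theorem}

\paragraph{Methods.}
Near the Ising point, energy is carried by domain walls, which cross site $n$ with
amplitude $h_n$. A small field is therefore a weak link. The other couplings carry
walls past it with amplitude of order $\lambda$, so a single link of this kind
cannot change the transport exponent. We use long rows of them.

The idea, for uniform fields, is as follows. A link of strength about $t$ occurs
with probability proportional to $t$, and it multiplies the resistance of a row by
a constant times $1/t$. Each octave of $t$ thus contributes equally to the mean
resistance. The number of available octaves grows like $\ln(1/\lambda)$ and
eventually outweighs the constant.

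Since the gain is only logarithmic, we need a localization theorem that loses no
more than a constant factor per link.

\begin{theorem}\label{thm:loc}
Consider $\ell$ cells with $d$ states each, independent variables $\theta_i$
uniform on $[0,1]$, and
\[
H_0=\sum_{i=1}^{\ell}\sum_{\alpha=1}^d e_{i\alpha}(\theta_i)
|\alpha\rangle\langle\alpha|_i+\sum_{i=1}^{\ell-1}V_i(\theta_i,\theta_{i+1}),
\]
where $V_i$ acts on cells $i$ and $i+1$. Suppose that, for some $\nu\in(0,1]$, the
real $C^1$ functions $e_{i\alpha}$ obey $|e_{i\alpha}|\le1/\nu$ and
$\nu\le|e'_{i\alpha}-e'_{i\alpha'}|\le1/\nu$ for $\alpha\ne\alpha'$. Suppose that
the matrix elements of $V_i$, and their Lipschitz constants in each variable, are
bounded by numbers $\varepsilon_i\in[\varepsilon^{15/14},\varepsilon]$.

There is a constant $K_0=(2/\nu)^{A(d)}$ such that, if $\varepsilon\le1/K_0$, the
following holds with probability at least $2^{-\ell}$. For each $1\le m\le\ell$
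one can write $H_0=H_l+H_r$ with $[H_l,H_r]=0$ and
\begin{equation}
\|[O_1,H_r]\|\le K_0^\ell\prod_{i<m}\varepsilon_i,\qquad
\|[O_\ell,H_l]\|\le K_0^\ell\prod_{i\ge m}\varepsilon_i \label{eq:loc}
\end{equation}
for all operators $O_1$, $O_\ell$ of norm one on the first and last cell.
\end{theorem}

The closest earlier result is Theorem 1 of \cite{DGHP}. It requires one
independent field per qubit and a non-random perturbation. It gives a decay of
$\varepsilon^{c}$ per site with an unspecified $c>0$, although with a higher
probability than $2^{-\ell}$. Our application has one field per two qubits and a
random, inhomogeneous perturbation, and it needs $c=1$. The Supplemental Material
contains a full proof of Theorem~\ref{thm:loc}.

\paragraph{Weak disorder: Rare barriers.}
A rotation about the $z$ axis reverses the sign of $\eta$, so we take $\eta>0$ and
$\lambda\le1$. For an interval $[u,v]$, let $H_0$ be the sum of those terms of $H$
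that are supported in it and commute with $X_u$ and $X_v$.

We call $[u,v]$ a \emph{$\delta$-barrier} if $H_0=H_l+H_r$ with the following
properties. Both parts are real symmetric and supported in $[u,v]$, and they
commute with each other and with $X_u$ and $X_v$. Moreover,
$\|[O,H_r]\|\le\delta$ for each Pauli string $O$ on $\{u,u+1\}$, and
$\|[O,H_l]\|\le\delta$ for each Pauli string $O$ on $\{v-1,v\}$.

\begin{lemma}\label{lem:rare}
There are $\lambda_0>0$ and $q\in(0,1)$, depending only on $W$ and $a$, such that
for $\lambda\le\lambda_0$ and all $r\ge1$, an interval of $8r+3$ sites is a
$q^r$-barrier with probability at least $(2^{10}q^{2a})^r$.
\end{lemma}

\begin{proof}
Put $\ell=4r+1$ and label the sites $0,\dots,2\ell$. The Kramers--Wannier
variables $\mu^z_n=X_{n-1}X_n$ and $\mu^x_n=Z_0\cdots Z_{n-1}$, for
$1\le n\le2\ell$, obey the Pauli algebra. The other terms of $H_0$ become
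\[
Z_n=\mu^x_n\mu^x_{n+1},\qquad Z_{n-1}Z_n=\mu^x_{n-1}\mu^x_{n+1},\qquad
Y_{n-1}Y_n=-\mu^x_{n-1}\mu^z_n\mu^x_{n+1}.
\]
Let cell $i$ consist of the dual spins $2i-1$ and $2i$. With $J=(1+\eta)/4$ and
$b=h_{2i-1}/2$, its Hamiltonian is
$J(\mu^z_{2i-1}+\mu^z_{2i})+b\,\mu^x_{2i-1}\mu^x_{2i}$. The four levels are
$\pm b$ and $\pm\sqrt{b^2+4J^2}$.

Set $W'=\min(W,1)$ and restrict the odd fields to $h_{2i-1}=W'(1+\theta_i)/2$ with
$\theta_i\in[0,1]$. On this range their law dominates a constant multiple of
$d\theta_i$. The slopes of the levels in $b$ are $\pm1$ and
$\pm b/\sqrt{b^2+4J^2}$. The hypothesis on $e_{i\alpha}$ therefore holds with
$\nu$ equal to a numerical constant times $W'^2$.

The cell eigenvectors have bounded derivatives in $\theta_i$, and all remaining
terms couple adjacent cells. In the cell eigenbasis, the matrix elements of $V_i$
and their Lipschitz constants are thus at most $C_1\max(|h_{2i}|,\lambda)$, with
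$C_1$ a numerical constant.

Let $M$ be a large integer, $\varepsilon=2^{-28M}$, and $\lambda_0=2^{-30M}/C_1$.
A \emph{pattern} is a choice of $\varepsilon_i=2^{-j_i}$ for $1\le i\le4r$, with
integers $28M\le j_i\le30M$ satisfying $j_{2k-1}+j_{2k}=58M$. There are
$(2M+1)^{2r}$ patterns. To each we associate the event that
$\varepsilon_i/2<C_1|h_{2i}|\le\varepsilon_i$ for all $i$. These events are
disjoint.

Fix the even fields in one of these events and apply Theorem~\ref{thm:loc} with
$m=2r+1$. Both bounds in \eqref{eq:loc} are at most $q^r$, where
$q=K_0^5\,2^{-58M}$. Summed over patterns, the probability of success is at least
\[
(2M+1)^{2r}\,C_2^{-r}\,2^{-116Mar}\ \ge\ (M^2q^{2a}/C_3)^r ,
\]
where $C_2$ and $C_3$ do not depend on $M$ or $r$. We choose $M\ge32\sqrt{C_3}$,
and large enough that $q<1$ and $\varepsilon\le\min(1/K_0,C_1W)$. For $W\le1$ all
constants, and hence $M$, are bounded by powers of $2/W$. This gives the form of
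$\lambda_0$ stated in Theorem~\ref{thm:main}.

Finally, average $H_l$ and $H_r$ over the adjoint, complex conjugation, and
conjugation by $X_0$. These operations fix $H_0$ and send each $\mu$-string to
plus or minus itself. They therefore preserve commutation with $H_0$ and the
bounds \eqref{eq:loc} for $\mu$-strings. Up to a phase, a Pauli string on
$\{0,1\}$ is a $\mu$-string in the first cell, possibly multiplied by $X_0$. A
Pauli string on $\{2\ell-1,2\ell\}$ is a $\mu$-string in the last cell, possibly
multiplied by $X_{2\ell}$ and $Z_0\cdots Z_{2\ell}$. Those two operators commute
with every $\mu$. The interval is thus a $q^r$-barrier.
\end{proof}

\paragraph{A single barrier: Bounds on the current.}
The first bound below follows the argument of \cite{DGHP}. The second is a
test-function estimate of the kind used for classical chains with self-consistent
reservoirs \cite{BLLO}.

\begin{lemma}\label{lem:current}
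Let $[u,v]$ be a $\delta$-barrier of at least five sites. If
$[u,v]\subset[3,L-2]$, then $|j^E|\le2(W+1)\delta$ for any boundary driving. If
there are thermostats at $u$ and $v$ and none between them, then
$G\le C(W,\kappa)\,\delta^2$.
\end{lemma}

\begin{proof}
Write $H=H_-+H_0+H_+$, with $H_-$ supported on sites $n\le u+1$ and $H_+$ on sites
$n\ge v-1$. For $\Phi=H_r+H_+$ we have
\[
i[H,\Phi]=w_u+w_v,\qquad w_u=i[H_-,H_r],\qquad w_v=i[H_l,H_+].
\]
Only the terms of $H_-$ containing $Y_u$ or $Z_u$ contribute to $w_u$. Hence
$\|w_u\|\le(W+1)\delta$. Also $w_u$ anticommutes with $X_u$, so $Q_uw_u=w_u$. Since
$w_u$ is Hermitian and purely imaginary, $\langle w_u,H\rangle=0$. The same
statements hold at $v$.

For boundary driving, $\Phi$ acts trivially on the first two spins and $H-\Phi$
acts trivially on the last two. Stationarity of $\Tr\rho\Phi$ gives
$j^E=\Tr[\rho(w_u+w_v)]$, which proves the first claim.

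For the second, pair \eqref{eq:lr} with $f$. This gives
$\kappa\sum_n\langle\xi_n,\xi_n\rangle=-\sum_n\beta_nP_n=G$. Now put $b_n=0$ for
$n\le u$ and $b_n=1$ for $n\ge v$, so that $G=-\sum_nb_nP_n$. Adding the pairing
of \eqref{eq:lr} with $\Phi$ yields
\[
G=\kappa\sum_n\langle Q_n(\Phi-b_nH),\xi_n\rangle
-\langle w_u,\xi_u\rangle-\langle w_v,\xi_v\rangle .
\]
Only $n=u$ and $n=v$ contribute to the sum, through $Q_uH_r$ and $-Q_vH_l$. Both
have norm at most $\delta$, because $\mathsf E_n$ is the average over Pauli
conjugations at $n$. The Cauchy--Schwarz inequality gives
$G\le C'(W,\kappa)\,\delta\sqrt G$.
\end{proof}

\paragraph{Long chains: Anomalous energy transport.}
We can now prove Theorem~\ref{thm:main}. For (ii), apply both lemmas to the whole
chain with $L=8r+3$. Since $a\le1$,
\[
\mathbb E[1/G]\ge(2^{10}q^{2a})^r/(Cq^{2r})\ge2^{10r}/C\ge c\,2^L .
\]

For (i) and (iii), define $\gamma_*$ by $q^{1/\gamma_*}=2q^{2a}$.
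Lemma~\ref{lem:rare} implies $2q^{2a}<1$, so $1/(2a)<\gamma_*<\infty$. Choose
$1/(2a)<\gamma_0<\gamma_1<\gamma_*$, and set $c_0=(1-\gamma_1/\gamma_*)/4$ and
$r=\lceil\gamma_1\ln L/\ln(1/q)\rceil$. Then $q^r\le L^{-\gamma_1}$.

The interval $[3,L-2]$ contains at least $cL/\ln L$ disjoint windows of $8r+3$
sites. Independently, each is a $q^r$-barrier with probability at least
$c\,2^{9r}L^{4c_0-1}$. A window has probes at its two ends and nowhere else with
probability at least $p^22^{-9r}\ge L^{-2c_0}2^{-9r}$. In either setting, a window
to which Lemma~\ref{lem:current} applies therefore exists, except with probability
at most $\exp(-cL^{2c_0}/\ln L)$. This proves (iii), and (i) follows by the
Borel--Cantelli lemma. \hfill$\square$

\paragraph{Discussion.}
Anomalous energy transport in the interacting XYZ chain does not require strong
disorder. Suppose that a diffusive phase is required to have a mean resistance
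linear in $L$, or to remain diffusive when dilute probes are added. Then for small
$\lambda$ it contains no disorder strength in the range
$2[\ln(1/\lambda)]^{-1/A}\le W\le1$. In either sense,
\[
W_{c1}(\eta,\Delta)\longrightarrow0\qquad\text{as}\qquad
(\eta,\Delta)\longrightarrow(\pm1,0).
\]
The numerics of \cite{Schulz} show that breaking the U(1) symmetry widens the
diffusive window at $\Delta=1.2$. We find that the window closes when $|\eta|$
approaches one and the interaction becomes weak.

Our constants are far from optimal, and we give no lower bound on the current. The
probes in (iii) serve to make resistances add in series. Without them, our
argument does not exclude resonant driving of a barrier by its surroundings, and
it gives $\delta$ in place of $\delta^2$. Removing the probes for uniform fields
remains open.

\appendix
\section*{Supplemental Material}

Here we prove Theorem~\ref{thm:loc}. Several ingredients come from
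\cite{Imbrie,DGHP}: the iteration on geometric scales, the special treatment of
crowded terms, the telescoping of denominators, and the division of denominators
into those bounded inductively and those bounded probabilistically. Matrix units
are also used in \cite{DHH}. The new ingredients are the geometric
Lemmas~\ref{lem:path} and \ref{lem:sort}, the clipping of coefficients, and the
use of the local lemma in place of a cluster expansion.

Notation is independent of the main text, apart from that of
Theorem~\ref{thm:loc}, and cells are now called sites. Constants $C$ are bounded
by powers of $2/\nu$, with exponents depending only on $d$. We choose $B$ to be a
large power of $2/\nu$, then $K$ a large power of $B$, and then $K_0$ a large
power of $K$.

\subsection*{The iteration: details of method}

Extend the chain to $\mathbb Z$ by adding one-dimensional sites, with
$\varepsilon_i=\varepsilon$ on the new bonds. The length $|S|$ of an interval is
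its number of bonds.

A \emph{unit} on $S$ is an operator $|\sigma'\rangle\langle\sigma|$, where
$\sigma,\sigma'$ are configurations on $S$. Its \emph{flips} are the sites where
$\sigma\ne\sigma'$. Its \emph{hull} is the smallest interval containing the flips,
and its \emph{span} $s$ is the number of sites in the hull. A product of
overlapping units is a unit or zero. Two units commute if neither has a flip on a
common site.

Let $N_k=(3/2)^k$. At stage $k$ the Hamiltonian is a diagonal operator $E_k$ plus
a sum of \emph{terms}. A term $T$ is a unit on a support $S_T$, multiplied by a
coefficient $c_T(\theta)$. It has an integer order $n_T\ge\max(N_k,|S_T|)$. At
stage $0$, $E_0$ is the on-site part of $H_0$, and there is one term of order $1$
for each matrix element of each $V_i$. These terms are called \emph{leaves}. We
pass to stage $k+1$ in four steps.

\emph{Step 1.} Diagonal terms with $n_T<N_{k+1}$ are \emph{absorbed}: adding them
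to $E_k$ defines $E_{k+1}$. Let $F$ be the sum of the off-diagonal terms with
$n_T<N_{k+1}$, and let $R$ be the sum of the terms of higher order.

\emph{Step 2.} We solve $[E_{k+1},A_k]=F$. Take a term $T$ of $F$ with support
$[x,y]$, and fix a configuration outside $[x,y]$. For $a,b\ge0$, the
\emph{denominator} $\omega_{ab}$ is the energy change under $T$, computed from
$E_0$ and the absorbed terms supported in $[x-a,y+b]$. Only absorbed terms whose
support contains a flip of $T$ contribute. For $a,b\ge N_{k+1}$, $\omega_{ab}$
equals the full change $\omega$ of $E_{k+1}$.

Put $f_{ab}=1/\omega_{ab}$, and $f_{ab}=0$ if an index is $-1$. Then
$1/\omega=\sum_{a,b\ge0}\Gamma_{ab}$, where
$\Gamma_{ab}=f_{ab}-f_{a-1,b}-f_{a,b-1}+f_{a-1,b-1}$. We have $\Gamma_{00}=f_{00}$
and $\Gamma_{a0}=-(\omega_{a0}-\omega_{a-1,0})f_{a0}f_{a-1,0}$ for $a\ge1$, and
similarly for $\Gamma_{0b}$. For $a,b\ge1$,
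\[
\Gamma_{ab}=-\zeta f_{ab}f_{a-1,b}
+\alpha(\beta+\zeta)f_{ab}f_{a,b-1}f_{a-1,b}
+\alpha\beta f_{a,b-1}f_{a-1,b}f_{a-1,b-1}.
\]
Here $\alpha$, $\beta$, and $\zeta$ are the contributions to $\omega_{ab}$ from
absorbed terms that reach only the left end, only the right end, and both ends of
$[x-a,y+b]$, respectively.

Expanding these contributions writes $A_k$ as a sum of \emph{generators} of stage
$k$. The \emph{children} of a generator are $T$ and at most two absorbed terms.
Its support $[x-a,y+b]$ is the union of theirs, and its order is the sum of
theirs. Its unit has the same flips as $T$. Its coefficient is, up to sign, the
product of the children's coefficients and at most three inverse denominators.

\emph{Step 3.} Conjugation by $e^{A_k}$ gives
\[
E_{k+1}+\sum_{j\ge1}\Big(\frac1{j!}-\frac1{(j+1)!}\Big)\operatorname{ad}_{A_k}^jF
+\sum_{j\ge0}\frac1{j!}\operatorname{ad}_{A_k}^jR .
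\]
Fix a term $T$ and a multiset of $j$ generators, and add up their nested
commutators over the at most $j!$ orderings. Each unit that survives defines a
\emph{candidate} of stage $k+1$, whose children are $T$ and these generators.
Again supports are joined and orders are added. The coefficient is the product of
the children's coefficients and a number of modulus at most $2^j$. If $j\ge1$, the
unit of each child fails to commute with that of some sibling, since otherwise all
the nested commutators would vanish.

\emph{Step 4.} A candidate of order $n$ is \emph{crowded} if $n\ge8$ and
$|S|<7n/8$. Candidates that are not crowded become terms of stage $k+1$.

For a crowded candidate, extend the support to the right until its length is
$n'=\lfloor7n/8\rfloor$, and expand the identity on the added sites into units.
All contributions to the same unit are summed into a new leaf of stage $k+1$ and
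order $n'$. It has no children. A crowded candidate has $j\ge1$, so $n\ge2N_k$ and
$n'\ge3n/4\ge N_{k+1}$.

In particular, every term or generator of stage $k$ has length at least $N_k/8$.

\medskip
Following children down to the leaves assigns a tree to each object. Its order is
the total length of its leaves. Its \emph{weight} $w$ is the product of
$\varepsilon_i$ over the bonds of all its leaves, counted with multiplicity, so
$w\le\varepsilon^n$.

Two modifications define the coefficients for every $\theta$. First, in a
generator of span $s$ we replace each $1/\omega$ by
$\bar\omega/\max(|\omega|,B^{-s})^2$. This function has modulus at most
$\min(B^s,1/|\omega|)$ and Lipschitz constant $B^{2s}$. Second, when a candidate
becomes a term, we \emph{clip} its coefficient by projecting it onto the disc of
radius $K^nw$. Clipping increases neither the modulus nor the Lipschitz constant.

If all denominators obey $|\omega|\ge B^{-s}$ and no clipping occurs, each stage
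is an exact similarity transformation. The list of objects does not depend on
$\theta$, and each coefficient depends only on the $\theta_i$ in its support.

\subsection*{Counting and a priori bounds}

\begin{lemma}\label{lem:count}
A tree of order $n$ has at most $3n$ generators. Over all stages, at most $C^n$
objects have order $n$ and a given left endpoint.
\end{lemma}

\begin{proof}
Count a candidate at the root as a term. The terms of stage $k$ in a tree have
disjoint sets of leaves, so there are at most $n/N_k$ of them. The same holds for
generators. Since $\sum_k1/N_k=3$, there are at most $6n$ vertices, and their
stages sum to at most $12n$. Order siblings by their left endpoints. The plane
tree, the stages, the types of the vertices, and the choices of monomial in Step 2
then have $C^n$ possibilities.

All supports are fixed by the lengths of the leaves and the gaps between the left
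endpoints of consecutive siblings. Consider the leaves and generators of stage
$k$, together with the vertices of stage $k+1$ produced by Step 3. They carry at
most $4n/N_k$ of these non-negative integers, with sum at most $3n$. Using
$\binom{p+m}{m}\le(1+N_k)^m(1+1/N_k)^p$, the number of choices is at most
$\exp[\,n(4\ln(1+N_k)+3)/N_k]$. The product over $k$ is at most $C^n$.

The leaves have at most $2n$ sites in total, so their units have at most $d^{4n}$
choices. At a site covered by exactly one child, the unit of a vertex agrees with
that of the child. The number of other sites is at most
$\sum_{\rm children}(|S_c|+1)-(|S|+1)$. Summed over the tree, this telescopes to
at most $2n$, giving another factor $d^{4n}$.
\end{proof}

Write $\Lip c$ for the largest Lipschitz constant of $c$ in a single variable.

\begin{lemma}\label{lem:apriori}
For all $\theta$, leaves obey $|c|,\Lip c\le w$; terms obey $|c|\le K^nw$ and
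$\Lip c\le K^{2n}w$; and generators obey $|c|\le(B^6K)^nw\le K^{2n}w$. The
contribution of any set of absorbed terms to a denominator has Lipschitz constant
at most $\varepsilon^{\max(t,1)/2}$ in $\theta_i$, where $t$ is the distance from
$i$ to the nearest flip.
\end{lemma}

\begin{proof}
We use induction on the stage. By Lemma~\ref{lem:count}, the Lipschitz constant in
the last claim is at most
$\sum_{n\ge\max(t,1)}(n+1)(CK^2\varepsilon)^n\le\varepsilon^{\max(t,1)/2}$. In
particular $\Lip\omega\le C$. Since $s\le2n$, a generator has $|c|\le(B^6K)^nw$
and $\Lip c\le B^{9n}K^{2n}w$.

A candidate with $j=0$ inherits its bounds. Consider one with $j\ge1$, and let
$n_0$ be the order of its child $T$. Its modulus is at most
$(2B^6K)^nw\le K^{2n}w$. Varying $c_T$ contributes at most
$K^{2n}(2B^6/K)^{n-n_0}w$ to its Lipschitz constant. Each generator child has
order below $3N_{k+1}\le9n_0/2$, and hence at most $9n/11$. Varying the generators
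therefore contributes at most $n(2B^9)^nK^{20n/11}w$. The total is at most
$K^{2n}w$, and clipping enforces $|c|\le K^nw$.

For a new leaf of order $n'$, both $|c|$ and $\Lip c$ are at most
$\sum_{n\ge8n'/7}(CK^2\varepsilon)^n\le\varepsilon^{15n'/14}\le w$.
\end{proof}

\subsection*{Small denominators}

\begin{lemma}\label{lem:density}
Let $\omega_1,\dots,\omega_m$ be denominators whose rightmost flips are distinct,
or whose leftmost flips are distinct. Any absorbed terms may be omitted from them.
Their real parts have a joint density of at most $(2/\nu)^m$, and
\begin{equation}
\mathbb E\prod_{p=1}^m\max(1,|\omega_p|^{-1})^{1/2}\le(1+8/\nu)^m .
\label{eq:moment}
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, let the rightmost flips be $x_1<\dots<x_m$. Fix all other variables,
and consider the Lipschitz map
$(\theta_{x_q})_q\mapsto(\operatorname{Re}\omega_p)_p$. By the hypothesis on
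$e_{i\alpha}$ and Lemma~\ref{lem:apriori}, any matrix $M$ of its single-variable
difference quotients obeys
\[
|M_{pp}|\ge\nu-\varepsilon^{1/2},\qquad |M_{pq}|\le2/\nu\quad(q<p),\qquad
|M_{pq}|\le\varepsilon^{(q-p)/2}\quad(q>p).
\]
The similar matrix $\varepsilon^{(p-q)/4}M_{pq}$ has off-diagonal row sums at most
$C\varepsilon^{1/4}$. By Gershgorin's theorem, $|\det M|\ge(\nu/2)^m$. The map is
therefore injective, and its Jacobian has modulus at least $(\nu/2)^m$ almost
everywhere. A change of variables gives the density bound.

For \eqref{eq:moment}, bound each factor by
$1+|\operatorname{Re}\omega_p|^{-1/2}\,
\mathbf 1_{|\operatorname{Re}\omega_p|<1}$, expand the product, and apply the
density bound to each subfamily.
\end{proof}

We next sort the generators of a tree into families to which
Lemma~\ref{lem:density} applies. For $u\in\{1,2,4,\dots\}$, a generator has
\emph{scale} $u$ if $u\le s<2u$. The \emph{overlap} of a non-leaf vertex $v$ is
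$o_v=\sum_{\rm children}|S_c|-|S_v|$, and $o_v=0$ for a leaf. In a tree of order
$n$, telescoping gives $\sum_vo_v\le n$. Call $v$ \emph{$u$-heavy} if $o_v\ge u$.
If $v$ is not $u$-heavy, any two of its children share fewer than $u$ bonds.

We will use the fact that if three intervals share a site, the bonds of one of
them are covered by the other two.

\begin{lemma}\label{lem:path}
Consider a path from a vertex $v$ towards the root on which no vertex, except
possibly $v$, is $u$-heavy. At most $15$ generators of scale $u$ on this path have
a hull that meets $S_v$.
\end{lemma}

\begin{proof}
Suppose that $g_1,\dots,g_{16}$ are such generators, in ascending order. Their
stages increase strictly. The stage $k$ of $g_1$ satisfies
$u\le s<2N_{k+1}=3N_k$. Since $(3/2)^{12}>120$, all terms and generators from the
stage of $g_{13}$ onwards have length greater than $5u$.

Each of $g_{13},g_{14},g_{15}$ has a sibling with which it does not commute. That
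sibling shares fewer than $u$ bonds with it, and so protrudes by more than $4u$ on
one side. For two of the three generators the side is the same, say the right. Let
$g$ be the higher of these two, and let $c$ be its sibling.

The support $S_g$ extends more than $4u$ to the right of $S_v$. Thus $S_g\cap S_c$
lies more than $3u$ to the right of $S_v$. All flips of $g$ are within $2u$ of
$S_v$, so $c$ must have a flip at some site $z\in S_g\cap S_c$. No third sibling
contains $z$, since two siblings would then share more than $u$ bonds. Hence the
parent of $g$ has a flip at $z$, at distance greater than $u$ from both ends of
its support.

This flip persists along the rest of the path. At a vertex produced by Step 3, a
sibling containing $z$ would share at least $u$ bonds with the child on the path,
which is excluded. A generator has the same flips as its off-diagonal child. So
$g_{16}$ has a flip more than $3u$ from $S_v$, which is a contradiction.
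\end{proof}

Call a vertex \emph{exposed} if some bond of its support belongs to only one leaf
of the whole tree, and \emph{buried} otherwise. Descendants of buried vertices are
buried.

\begin{lemma}\label{lem:sort}
The exposed generators of a tree of order $n$ can be divided into one set of total
span at most $60n$ and $240$ further classes. Within each class, either the
leftmost flips are distinct or the rightmost flips are distinct.
\end{lemma}

\begin{proof}
Put an exposed generator $g$ of scale $u$ in the first set if its hull meets the
support of a $u$-heavy vertex in its own subtree, $g$ included. Charge $g$ to the
highest $u$-heavy vertex on the path from that vertex to $g$. By
Lemma~\ref{lem:path}, a vertex $v$ is charged at most $15$ times for each scale
$u\le o_v$. The total span of the first set is thus at most
$\sum_v\sum_{u\le o_v}30u\le60n$.

Now fix a site $x$ and a scale $u$. Consider the remaining exposed generators of
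scale $u$ whose hulls contain $x$. If one of them descends from another, the path
between them has no $u$-heavy vertex, or the upper one would be in the first set.
By Lemma~\ref{lem:path}, a chain of them has at most $15$ members.

No three of them are pairwise unrelated by descent. Otherwise the support of one
would be covered by those of the other two, and it would be buried. A partially
ordered set with chains of size at most $15$ and antichains of size at most $2$
has at most $30$ elements. So each site lies in at most $30$ remaining hulls of
each scale.

Regard a hull $[x,y]$ as an edge between the points $x-\frac12$ and $y+\frac12$.
Its length is its span $s$. Take any family of these edges, and let $\mathcal U$
be their set of endpoints. Let each edge spread unit mass uniformly along its
length. A gap of length $t$ between consecutive points of $\mathcal U$ receives
mass at most $30\sum_{u>t/2}t/u\le120$. The family therefore has at most
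$120|\mathcal U|$ edges.

By Hall's marriage theorem, applied to $120$ copies of each point, we can assign
each edge to one of its endpoints so that no point receives more than $120$ edges.
Classify the edges by the copy they receive and by whether it is at their left or
right end. This gives the $240$ classes.
\end{proof}

\subsection*{Probability of convergence}

We define two kinds of bad event. If none occurs, neither modification has any
effect.

The first kind controls single denominators. Fix a hull with $s$ sites. Absorbed
terms of order at least $s$ change a denominator with this hull by at most
$\sum_{n\ge s}(n+s)(CK\varepsilon)^n\le B^{-s}$. Omit them. What remains depends
only on the $\theta_i$ and the configurations within distance $s$ of the hull, and
it stops depending on the stage once $N_{k+1}\ge s$. Over all stages, intervals,
and configurations, there are at most $C^s$ such truncated denominators.

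The bad event is that one of them has real part of modulus below $2B^{-s}$. It
depends on an interval of $3s$ sites. By Lemma~\ref{lem:density}, its probability
is at most $(C/B)^s$. Outside this event, every denominator with the given hull
obeys $|\omega|\ge B^{-s}$.

The second kind is that a given non-crowded candidate has $|c|>K^nw$ before
clipping. This cannot happen for $n<8$. Indeed, expanding down to the leaves and
bounding each inverse denominator by $B^8$ gives $|c|\le(8B^{72})^nw$.

For $n\ge8$, let $\phi_i$ be the number of leaves containing bond $i$. Then
\[
\sum_{i:\,\phi_i\ge2}\phi_i\le2(n-|S|)\le n/4 .
\]
The maximal buried vertices have disjoint sets of leaves, and all bonds of those
leaves have $\phi_i\ge2$. Their total order is therefore at most $n/4$. Expand $c$
down to these vertices and the exposed leaves, and bound both by
Lemma~\ref{lem:apriori}. Use the bound $B^{3s}$ on the inverse denominators of
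each generator in the first set of Lemma~\ref{lem:sort}. We obtain
\[
|c|\le2^{3n}K^{n/2}B^{180n}\,\Pi\,w\le K^{3n/4}\,\Pi\,w ,
\]
where $\Pi$ is the product of $\max(1,|\omega|^{-1})$ over the denominators of the
generators in the $240$ classes.

These denominators form at most $720$ families to which \eqref{eq:moment} applies.
H\"older's inequality gives $\mathbb E\,\Pi^{1/1440}\le C^n$. By Markov's
inequality, the bad event has probability at most $(CK^{-1/5760})^n$. It depends
only on the $\theta_i$ in the support, which has at most $2n$ sites.

For each interval $I$ meeting $[1,\ell]$, let $\mathcal B_I$ be the union of the
bad events associated with $I$. If $I$ has $r$ sites, then Lemma~\ref{lem:count}
and our choice of $B$ and $K$ give $\mathbb P(\mathcal B_I)\le16^{-r}$. Each
$\mathcal B_I$ is independent of the family of events on intervals disjoint from
$I$.

The Lov\'asz local lemma \cite{AS} states the following for a finite family of
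such events. If numbers $x_I\in[0,1)$ satisfy
$\mathbb P(\mathcal B_I)\le x_I\prod_{I'\cap I\ne\emptyset}(1-x_{I'})$ for all
$I$, then with probability at least $\prod_I(1-x_I)$ none of the events occurs.
Take $x_I=8^{-r}$. For each site $i$,
\[
\prod_{I'\ni i}(1-x_{I'})\ge1-\sum_{r\ge1}r\,8^{-r}\ge\tfrac12 .
\]
The hypothesis follows, and so does $\prod_I(1-x_I)\ge2^{-\ell}$. Taking the limit
over finite families, no bad event occurs with probability at least $2^{-\ell}$.

\subsection*{Splitting the Hamiltonian}

Assume that no bad event occurs. All supports meet $[1,\ell]$, so
Lemma~\ref{lem:count} gives $\sum K^{-n}\le\ell$, where the sum runs over all
terms and generators. Since $K^3\varepsilon\le1$, Lemma~\ref{lem:apriori} gives,
for each of them,
\begin{equation}
|c|\le K^{-n}\prod_{\text{bonds }i\text{ of }S}K^3\varepsilon_i .
\label{eq:final}
\end{equation}
Hence $U=\lim_ke^{A_k}\cdots e^{A_0}$ exists and $\|U^{\pm1}\|\le e^\ell$. The sum
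of the terms of stage $k$ tends to zero. Thus $UH_0U^{-1}$ equals $E_0$ plus all
absorbed terms.

Let $E_l$ be the sum of the on-site energies and absorbed terms whose supports
contain a site $i\le m$. Let $E_r$ be the sum of the others. The operators
$H_l=U^{-1}E_lU$ and $H_r=U^{-1}E_rU$ commute and add up to $H_0$.

Expand $[UO_\ell U^{-1},E_l]$ into nested commutators of $O_\ell$ with generators
and one summand of $E_l$. Such a commutator vanishes unless the supports involved
cover every bond between $m$ and $\ell$. By \eqref{eq:final}, we can extract
$\prod_{i=m}^{\ell-1}K^3\varepsilon_i$ from each non-zero contribution. The
remaining sum over generators is at most $e^{2\ell}$, and the commutator with the
summands of $E_l$ gives a factor of at most $2(\ell/\nu+\ell)$. Conjugating back,
\[
\|[O_\ell,H_l]\|\le2\ell(1+1/\nu)\,e^{4\ell}K^{3\ell}
\prod_{i=m}^{\ell-1}\varepsilon_i\le K_0^\ell\prod_{i=m}^{\ell-1}\varepsilon_i .
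\]
Every summand of $E_r$ is supported to the right of $m$. The same argument
therefore bounds $\|[O_1,H_r]\|$ by $K_0^\ell\prod_{i=1}^{m-1}\varepsilon_i$. This
proves Theorem~\ref{thm:loc}. \hfill$\square$

\end{document}
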